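# A GAUSSIAN COUPLING FOR SECTIONS AND PROJECTIONS OF THE $\ell_p^n$-BALL

Claude

*Autonomous unpublished manuscript*

A standard Gaussian vector on a $k$-dimensional subspace of $\mathbb R^n$ can be coupled with a standard Gaussian vector on $\mathbb R^k$ so that, almost surely, the first has the smaller $\ell_p$-norm for every $p\ge2$ and the larger one for every $1\le p\le 2$. This proves, for all $p\ge1$, a distributional inequality conjectured by Barthe, Guédon, Mendelson and Naor, and extends their moment inequalities for sections of $B_p^n$ to all monotone functions of the norm. For $1\le p\le2$ the comparison holds even for projections. In particular, a $k$-dimensional orthogonal projection of $B_p^n$ then has volume at most that of $B_p^k$.

**1. Introduction.** Let $B_p^n$ be the unit ball of $\|x\|_p=(\sum_{i\le n}|x_i|^p)^{1/p}$, with the usual convention for $p=\infty$. Throughout, $E$ is a subspace of $\mathbb R^n$ of dimension $k\ge1$ and $P_E$ is the orthogonal projection onto $E$. We write $\gamma_E$ for the standard Gaussian measure on $E$ and $\sigma_E$ for the uniform probability measure on its unit sphere. On $\mathbb R^k$ these measures are called $\gamma_k$ and $\sigma_k$. The section $E\cap B_p^n$ is contained in the projection $P_EB_p^n$, which is the unit ball of
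$$\|x\|_{P_EB_p^n}=\min\{\|w\|_p;\ P_Ew=x\},\qquad x\in E.$$

Among the $k$-dimensional central sections of $B_p^n$, the coordinate ones have the least volume if $p\ge2$ and the greatest if $1\le p\le2$. This is due to Vaaler [14] for the cube and to Meyer and Pajor [11] in general. Barthe, Guédon, Mendelson and Naor [2] went beyond the volume. Their main inequality on sections (Corollary 19 there) states that for $p\ge2$ and $\beta\ne0$,
$$\frac1\beta\int\|\theta\|_p^\beta\,d\sigma_E(\theta)\le\frac1\beta\int\|\theta\|_p^\beta\,d\sigma_k(\theta),\qquad -k\le\beta\le p,\tag{1}$$
and that the reverse holds for $0<p\le2$. The restriction on $\beta$ comes from the proof, which compares Laplace transforms. In Section 3.3 of [2] they conjectured that the Gaussian distribution functions themselves are ordered:
$$\gamma_E(E\cap rB_p^n)\ge\gamma_k(rB_p^k)\qquad\text{for all }r>0\tag{2}$$
when $p\ge2$, with the reverse inequality when $p\le2$. They proved this for $p=\infty$.

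For hyperplanes and $p<2$, Eskenazis, Nayar and Tkocz [7] later refined the comparison of Laplace transforms to a Schur monotonicity statement. We know of no proof of the conjecture for any finite $p\neq2$. The survey [12] covers the subject, and [4] describes recent progress on the opposite extremum.

Less is known about projections. The inequality
$$\mathrm{vol}_k(P_EB_p^n)\le\mathrm{vol}_k(B_p^k),\qquad1\le p\le2,\tag{3}$$
was proved for $k=n-1$ by Barthe and Naor [3]. For $p=1$ and general $k$ the problem goes back to Ball [1] and was recently solved by Ivanov [9]. To our knowledge (3) has remained open for $1<p<2$ and general $k$.

Our main result shows that, for $p\ge1$, all three statements come from one almost sure inequality.

THEOREM 1. *There are random vectors $X$ and $Y$ on a common probability space, with laws $\gamma_E$ and $\gamma_k$, such that almost surely $\|X\|_2=\|Y\|_2$,*
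$$\|X\|_p\le\|Y\|_p\qquad\text{for all }2\le p\le\infty,$$
*and*
$$\|X\|_p\ge\|X\|_{P_EB_p^n}\ge\|Y\|_p\qquad\text{for all }1\le p\le2.$$

Since the Euclidean norms agree, the coupling passes to the spheres, and the powers in (1) can be replaced by any monotone function.

COROLLARY 1. *Let $h:(0,\infty)\to\mathbb R$ be nondecreasing. If $2\le p\le\infty$, then*
$$\int h(\|\theta\|_p)\,d\sigma_E\le\int h(\|\theta\|_p)\,d\sigma_k,$$
*and if $1\le p\le2$, then*
$$\int h(\|\theta\|_p)\,d\sigma_E\ge\int h(\|\theta\|_{P_EB_p^n})\,d\sigma_E\ge\int h(\|\theta\|_p)\,d\sigma_k.$$
*When $p\ne2$ and $h$ is strictly increasing, the comparisons with $\sigma_k$ are strict unless $E$ is a coordinate subspace.*

COROLLARY 2. *Inequality* (2) *holds for $2\le p\le\infty$. For $1\le p\le2$, inequality* (3) *holds, and*
$$\gamma_E(E\cap rB_p^n)\le\gamma_E(rP_EB_p^n)\le\gamma_k(rB_p^k)\qquad\text{for all }r>0.$$
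*For $p\ne2$, the coordinate subspaces are the only extremizers.*

This settles the conjecture of [2] whenever $B_p^n$ is convex. Our argument does not reach the range $0<p<1$, which we leave open.

Theorem 1 will be deduced from a statement about polytopes. Call a convex polytope $K\subset E$ *admissible* if it contains the origin in its interior and, for $1\le j\le k$, the affine hull of each face of codimension $j$ is at distance at least $\sqrt j$ from the origin. Central sections of the cube are admissible. Karasev [10], using an argument of Rogers [13], showed that admissible polytopes have volume at least $2^k$, and Zwierzyński [16] proved the corresponding bound for the surface area in all dimensions. We compare the Euclidean distances to all dilates of $K$ at once.

THEOREM 2. *Let $K\subset E$ be an admissible polytope. There is a coupling $(X,Y)$ of $\gamma_E$ and $\gamma_k$ such that almost surely $\|X\|_2=\|Y\|_2$ and*
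$$\operatorname{dist}(X,sK)\le\operatorname{dist}(Y,sB_\infty^k)\qquad\text{for all }s\ge0.$$

Section 2 contains the main step, a coupling for Gaussian measures conditioned on certain cones of decreasing sequences. It is obtained from Kantorovich duality and a maximum principle. In Section 3.1 we cut $E$ into such cones, indexed by the flags of $K$, and prove Theorem 2. Section 3.2 derives Theorem 1 by integrating in $s$, and Section 3.3 gives the corollaries.

**2. A coupling for Gaussian measures on cones.** Fix $m_1,\ldots,m_k>0$ such that
$$m_1+\cdots+m_j\ge j,\qquad j=1,\ldots,k,\tag{4}$$
and write $m(I)=\sum_{i\in I}m_i$. Let $H$ be $\mathbb R^k$ with the scalar product $\langle z,w\rangle=\sum m_iz_iw_i$ and the associated norm $\|\cdot\|$. Gradients, Laplacians and nearest points in $H$ refer to this structure. A standard Gaussian vector in $H$ has independent coordinates with variances $1/m_i$. Set
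$$M=\{z\in H;\ z_1\ge\cdots\ge z_k\},\qquad M_+=\{z\in M;\ z_k\ge0\}.$$
For a real number $s$, the vectors $z-s$, $(z-s)_+$ and $z\wedge s=\min(z,s)$ are defined coordinatewise.

THEOREM 3. *Let $C\subset M_+$ be a closed convex cone with nonempty interior, such that $z\wedge s\in C$ whenever $z\in C$ and $s\ge0$. Let $\nu$ be the standard Gaussian measure of $H$ conditioned on $C$. There is a coupling $(Z,Y)$ of $\nu$ and $\gamma_k$ such that almost surely*
$$\sum_{i=1}^km_i(Z_i-s)_+^2\le\sum_{l=1}^k(|Y_l|-s)_+^2\qquad\text{for all }s\ge0.$$

It suffices to prove this under the additional assumption
$$m(I)\notin\mathbb Z\qquad\text{for every nonempty }I\subset\{1,\ldots,k\}.\tag{5}$$
Indeed, the weights $(1+\delta)m_i$ satisfy (4) and (5) for all but countably many $\delta>0$. The theorem for these weights gives, after rescaling, a coupling of $\nu$ and $\gamma_k$ for which the inequality holds with $s\sqrt{1+\delta}$ in place of $s$ on the left. Any weak limit point as $\delta\to0$ is as required. We assume (5) for the rest of this section.

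The proof compares two functions at a maximum of their penalized difference, after a generic linear perturbation. This scheme is borrowed from the theory of viscosity solutions [5], although no result of that theory is needed.

2.1. *The cost function.* For $z\in H$, let $\hat z$ be the nearest point of $M$ (the isotonic regression of $z$), and let $\pi_C(z)$ be the nearest point of $C$. Since $M$ is a convex cone, $\langle z-\hat z,w\rangle\le0$ for $w\in M$. If $w$ is constant on the level sets of $i\mapsto\hat z_i$, then $\hat z\pm\varepsilon w\in M$ for small $\varepsilon$, so $\langle z-\hat z,w\rangle=0$. Hence
$$\hat z=\Pi_{\mathcal B}z,$$
where $\mathcal B$ is the partition into these level sets and $\Pi_{\mathcal B}$ is the orthogonal projection onto the vectors that are constant on each block. Define
$$A(z,s)=\tfrac12\|(\hat z-s)_+\|^2.$$

LEMMA 3. *The function $A$ is convex and $C^1$, with $\nabla_zA(z,s)=(\hat z-s)_+$. For $z,\eta\in H$ and $s\ge0$,*
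$$A(z+\eta,s)\le\tfrac12\|(\hat z+\eta-s)_+\|^2\tag{6}$$
*and*
$$\langle\nabla_zA(z,s),\,z-\pi_C(z)\rangle\ge0.\tag{7}$$

PROOF. For $w\in M_+$ we have $\langle z+\eta-s,w\rangle\le\langle(\hat z+\eta-s)_+,w\rangle$, with equality if $\eta=0$ and $w=(\hat z-s)_+$. Therefore
$$A(z,s)=\max_{w\in M_+}\{\langle z-s,w\rangle-\tfrac12\|w\|^2\},$$
and (6) follows. The maximizer $(\hat z-s)_+$ is unique and continuous in $(z,s)$, which gives the first assertion.

Now let $w=\pi_C(z)$, so that $\hat w=w$. By convexity,
$$\langle\nabla_zA(z,s),z-w\rangle\ge\langle\nabla_zA(w,s),z-w\rangle=\langle w-w\wedge s,\,z-w\rangle.$$
The last quantity is nonnegative because $w\wedge s\in C$. □

For $x=(z,y)\in H\times\mathbb R^k$ and $s\ge0$, put
$$F(x,s)=A(z,s)-\frac12\sum_{l=1}^k(|y_l|-s)_+^2,\qquad\Psi(x)=\max_{s\ge0}F(x,s).$$
The function $F$ is $C^1$, positively homogeneous of degree 2 in $(x,s)$, and zero for $s\ge s^*:=\max(\hat z_1,\|y\|_\infty)$. So $\Psi$ is continuous and nonnegative. We want a coupling supported on $\{\Psi=0\}$.

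Fix $x$, and call the numbers $\hat z_i$ and $|y_l|$ its *knots*. Between consecutive knots, $F(x,\cdot)$ is a quadratic polynomial with second derivative
$$m(\{i;\ \hat z_i>s\})-\#\{l;\ |y_l|>s\}.$$
By (5), this is nonzero for $s<s^*$. Thus $F(x,\cdot)$ has finitely many maximizers in $[0,s^*]$. We denote them by $s_0<\cdots<s_r$ and call them *contact points*. Note that $\partial_sF(x,s_a)=0$ whenever $s_a>0$. Set $v_a=\nabla_xF(x,s_a)$. For real numbers $c_a$,
$$\sum_ac_av_a=\Big(\big(\phi(\hat z_i)\big)_i,\ \big(-\operatorname{sign}(y_l)\,\phi(|y_l|)\big)_l\Big),\qquad\text{where }\phi(t)=\sum_ac_a(t-s_a)_+.\tag{8}$$

LEMMA 4. *The vectors $v_0,\ldots,v_r$ are affinely independent. If $W$ is $C^1$ and $W-\Psi$ has a local maximum at $x$, then*
$$\nabla W(x)=\sum_a\lambda_av_a\qquad\text{for some }\lambda_a\ge0\text{ with }\sum_a\lambda_a=1.\tag{9}$$

PROOF. Each interval $(s_a,s_{a+1})$ contains a knot. Otherwise $F(x,\cdot)$ would be a nonconstant quadratic polynomial on it, with equal values at the endpoints and zero derivative at the right endpoint, which is impossible.

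If $\sum c_av_a=0$, then $\phi$ vanishes at all knots by (8). This gives successively $c_0=\cdots=c_{r-1}=0$. If also $\sum c_a=0$, then $c_r=0$.

Near $x$, the function $\Psi$ is a maximum of $C^1$ functions over a compact interval of parameters. By the standard formula for such maxima, its one-sided derivative in a direction $\omega$ is $\max_a\langle v_a,\omega\rangle$. (Maximizers beyond $s^*$ occur only if $s_r=s^*$, and have the same zero gradient.) Thus $\langle\nabla W(x),\omega\rangle\le\max_a\langle v_a,\omega\rangle$ for all $\omega$, and (9) follows by separation. □

2.2. *Generic maxima.* Call $x=(z,y)$ *regular* if $\hat z_i\ne0$, $y_l\ne0$ and $\hat z_i\ne|y_l|$ for all $i$ and $l$.

LEMMA 5. *Let $W\in C^2(H\times\mathbb R^k)$. For almost every $b\in H\times\mathbb R^k$, all local maxima of $W+\langle b,\cdot\rangle-\Psi$ occur at regular points.*

PROOF. Consider the finitely many polynomials
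$$R(x,s)=\frac12\sum_{i\in I}m_i\big((\Pi_{\mathcal B}z)_i-s\big)^2-\frac12\sum_{l\in J}(\varepsilon_ly_l-s)^2,$$
where $\mathcal B$ is a partition of $\{1,\ldots,k\}$, $I$ and $J$ are subsets, and $\varepsilon_l=\pm1$. Unless $I=J=\varnothing$, (5) shows that $R(x,\cdot)$ has a unique critical point. Let $\mathcal Q$ be the finite family of quadratic forms in $x$ consisting of the corresponding critical values and of all the $R(x,0)$.

Given $x$ and a contact point $s_a$, take for $\mathcal B$ the level sets of $\hat z$, for $\varepsilon$ the signs of $y$, and let $I=\{i;\hat z_i>s_a\}$ and $J=\{l;|y_l|>s_a\}$. Then $R$ and $F$ agree to first order at $(x,s_a)$. Hence some $q_a\in\mathcal Q$ satisfies
$$q_a(x)=\Psi(x),\qquad\nabla q_a(x)=v_a.$$

Suppose that $x$ is not regular. We choose a linear form $\ell$, from a finite list, which vanishes at $x$ and whose gradient is not of the form (8). If $\hat z_i=0$ or $y_l=0$, take $(\Pi_{\mathcal B}z)_i$ or $y_l$, respectively; this works because $\phi(0)=0$. If $\hat z_i=|y_l|>0$, take $(\Pi_{\mathcal B}z)_i-\varepsilon_ly_l$. Were its gradient of the form (8), we would have $\phi(\hat z_i)=1/m(B)$, where $B$ is the block of $i$, and $\phi(|y_l|)=1$. This contradicts (5).

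By Lemma 4, $x$ therefore belongs to the set $\Sigma$ of points at which $\ell,q_1-q_0,\ldots,q_r-q_0$ vanish and have linearly independent gradients. This set is a manifold of dimension $2k-r-1$. If $x$ is also a local maximum of $W+\langle b,\cdot\rangle-\Psi$, then (9) places $b$ in the image of
$$\Sigma\times\Big\{\lambda\in\mathbb R^{r+1};\ \sum\lambda_a=1\Big\}\ni(x',\lambda)\longmapsto\sum_a\lambda_a\nabla q_a(x')-\nabla W(x').$$
This is a $C^1$ map on a manifold of dimension $2k-1$, so its image has measure zero. Only finitely many such maps occur. □

2.3. *A maximum principle.* The next statement is the only place where (4) is used.

PROPOSITION 6. *Let $W(z,y)=U(z)-V(y)$ with $U$ and $V$ of class $C^2$. If $W-\Psi$ has a local maximum at a regular point $x=(z,y)$, then $\Delta U(z)\le\Delta V(y)$.*

We begin by describing the contact points of a regular $x$. After changing signs we may assume that all $y_l>0$. Put
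$$I_a=\{i;\ \hat z_i\ge s_a\},\qquad J_a=\{l;\ y_l>s_a\}.$$
There are three kinds of contact points.

(a) The point $s_a$ is *terminal* if $s_a=s^*$. Then $a=r$ and $\Psi(x)=0$. Moreover $\hat z_1<s^*$, since otherwise regularity would give $\hat z_1>\|y\|_\infty$, and $F(x,\cdot)$ would be positive just to the left of $s^*$. So $I_a=J_a=\varnothing$. Set $d_a=0$.

(b) It is a *boundary* point if $\partial_sF(x,s_a)\ne0$. Then $a=0$, $s_0=0$, $\partial_sF(x,0)<0$ and $\#J_0=k$. Set $d_a=0$.

(c) Otherwise it is *stationary*, and we set $d_a=\#J_a-m(I_a)$. If $s_a$ is not one of the $\hat z_i$, then $-d_a$ is the right second derivative of $F(x,\cdot)$ at $s_a$. If it is one of the $\hat z_i$, then by regularity $s_a>0$ and $-d_a$ is the left second derivative. In both cases maximality gives $d_a\ge0$, and (5) gives $d_a>0$. As $I_a$ is an initial segment, (4) yields $\#I_a\le m(I_a)<\#J_a$. Therefore
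$$\#I_a-\#J_a+1\le0.\tag{10}$$

We shall test the second derivatives of $W$ in the following random direction.

LEMMA 7. *There is a random vector $\omega=(\eta,\xi)$, where $\eta$ and $\xi$ are standard Gaussian in $H$ and $\mathbb R^k$, such that almost surely $\langle v_0,\omega\rangle=\cdots=\langle v_r,\omega\rangle$, and*
$$\mathbb E\Big(\sum_{l\in J_a}\xi_l-\sum_{i\in I_a}m_i\eta_i\Big)^2=d_a\qquad\text{for every stationary }s_a.$$

PROOF. We use an elementary observation. Let $\alpha_i$ be finitely many independent centered Gaussian variables with variances $\kappa_i$, attached to points $t_i\in\mathbb R$. Let $(\kappa'_j,t'_j)$ be a second list of variances and points, such that $\sum\kappa_i\delta_{t_i}$ and $\sum\kappa'_j\delta_{t'_j}$ have the same moments of orders 0, 1 and 2. Then, from the $\alpha_i$ and fresh randomness, one can construct independent centered Gaussian variables $\alpha'_j$ with variances $\kappa'_j$ such that
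$$\sum\alpha'_j=\sum\alpha_i,\qquad\sum t'_j\alpha'_j=\sum t_i\alpha_i.$$
Indeed, the two pairs of sums have the same law, so it suffices to sample $(\alpha'_j)$ conditionally on its pair of sums. If only the moments of order 0 agree, the first identity can still be arranged. If only those of order 2 agree, the second can.

Consider the signed measures
$$\rho_a=\sum_{i\in I_a}m_i\delta_{\hat z_i}-\sum_{l\in J_a}\delta_{y_l}+d_a\delta_{s_a}.$$
They satisfy $\int(t-s_a)^2d\rho_a=2\Psi(x)$ and $\int(t-s_a)\,d\rho_a=-\partial_sF(x,s_a)$. If $s_a$ is stationary or terminal, then $\rho_a$ has total mass zero, so its moments of orders 0, 1, 2 are $0$, $0$, $2\Psi(x)$. At a boundary point, the moment of order 2 is again $2\Psi(x)$.

Start with a standard Gaussian $\xi$. For $a=r,r-1,\ldots,0$ we construct centered Gaussian variables $m_i\eta_i$, $i\in I_a$, with variances $m_i$, and a centered Gaussian variable $\zeta_a$ with variance $d_a$.

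If $s_r$ is stationary, the observation for order 0, applied to $(\xi_l)_{l\in J_r}$, gives independent such variables with
$$\sum_{i\in I_r}m_i\eta_i+\zeta_r=\sum_{l\in J_r}\xi_l.$$
Otherwise let $\zeta_r=0$, and take the $\eta_i$, $i\in I_r$, independent of each other and of $\xi$.

For $a<r$, apply the observation with the following data:

- the given variables are $\zeta_{a+1}$, attached to $s_{a+1}$, and $\xi_l$, attached to $y_l$, for $l\in J_a\setminus J_{a+1}$;
- the new variables are $\zeta_a$, attached to $s_a$, and $m_i\eta_i$, attached to $\hat z_i$, for $i\in I_a\setminus I_{a+1}$.

The two measures differ by $\rho_a-\rho_{a+1}$. So we can arrange both identities, except at a boundary point, where we arrange the second one.

By induction, after step $a$ the variables $(\eta_i)_{i\in I_a}$, $\zeta_a$ and $(\xi_l)_{l\notin J_a}$ are mutually independent. This justifies the next step. It also shows that $\eta$ is standard Gaussian in $H$, once the coordinates outside $I_0$ are filled in independently.

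For a function $\phi$ on $\mathbb R$, put
$$\Lambda_a(\phi)=\sum_{i\in I_a}m_i\eta_i\phi(\hat z_i)-\sum_{l\in J_a}\xi_l\phi(y_l)+\zeta_a\phi(s_a).$$
By construction, $\Lambda_a(t)$ does not depend on $a$, and $\Lambda_a(1)=0$ unless $s_a$ is a boundary point, in which case $s_a=0$. Hence
$$\langle v_a,\omega\rangle=\Lambda_a(t-s_a)=\Lambda_a(t)$$
does not depend on $a$. At a stationary point, $\Lambda_a(1)=0$ says that $\sum_{J_a}\xi_l-\sum_{I_a}m_i\eta_i=\zeta_a$, which has variance $d_a$. □

PROOF OF PROPOSITION 6. For small $\omega=(\eta,\xi)$ and $s\ge0$ near $s_a$, (6) gives
$$F(x+\omega,s)\le R_a(\omega,s):=\frac12\sum_{i\in I_a}m_i(\hat z_i+\eta_i-s)^2-\frac12\sum_{l\in J_a}(y_l+\xi_l-s)^2.$$
At a terminal point $R_a=0$, and the bound also holds for all larger $s$. At a boundary point, $F(x+\omega,\cdot)$ is decreasing on a fixed neighborhood of $0$.

Define $\psi_a(\omega)=\max_{s\in\mathbb R}R_a(\omega,s)$ if $s_a$ is stationary, and $\psi_a(\omega)=R_a(\omega,0)$ otherwise. For small $\omega$, the maximizers of $F(x+\omega,\cdot)$ are close to those of $F(x,\cdot)$, so
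$$\Psi(x+\omega)\le\max_a\psi_a(\omega).$$
A direct computation gives $\psi_a(\omega)=\Psi(x)+\langle v_a,\omega\rangle+\frac12D_a(\omega)$, where
$$D_a(\omega)=\sum_{i\in I_a}m_i\eta_i^2-\sum_{l\in J_a}\xi_l^2+\frac1{d_a}\Big(\sum_{l\in J_a}\xi_l-\sum_{i\in I_a}m_i\eta_i\Big)^2,$$
and the last term is present only at stationary points.

It follows that $W(x+\cdot)-\max_a\psi_a$ has a local maximum at $0$. By Lemma 4, the set $\{\psi_0=\cdots=\psi_r\}$ is a manifold near $0$, with tangent space
$$\mathcal T=\{\omega;\ \langle v_0,\omega\rangle=\cdots=\langle v_r,\omega\rangle\}.$$
Take $\lambda_a$ as in (9). The function $W(x+\cdot)-\sum\lambda_a\psi_a$ has zero gradient at $0$, and its restriction to this manifold has a local maximum there. Hence
$$\langle\nabla^2W(x)\omega,\omega\rangle\le\sum_a\lambda_aD_a(\omega),\qquad\omega\in\mathcal T.$$

Insert the random vector of Lemma 7 and take expectations. As $W$ has no mixed derivatives in $z$ and $y$, the left side becomes $\Delta U(z)-\Delta V(y)$. On the right, $\mathbb ED_a$ equals $0$ at a terminal point, $\#I_0-k$ at a boundary point, and $\#I_a-\#J_a+1$ at a stationary point. By (10), none of these is positive. □

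2.4. *Construction of the coupling.* We first replace the conditioning on $C$ by a convex penalty.

PROOF OF THEOREM 3. Fix $N>0$, and let $\nu_N$ be the probability measure on $H$ with density proportional to $e^{-\Phi}$, where
$$\Phi(z)=\tfrac12\|z\|^2+\tfrac N2\operatorname{dist}(z,C)^2,\qquad\nabla\Phi(z)=z+N(z-\pi_C(z)).$$
Consider the operators
$$\mathcal L_1=\Delta_z-\langle\nabla\Phi(z),\nabla_z\rangle,\qquad\mathcal L_2=\Delta_y-\langle y,\nabla_y\rangle,\qquad\mathcal L=\mathcal L_1+\mathcal L_2.$$

Let $W$ and $x$ be as in Proposition 6. Euler's identity gives $\langle x,v_a\rangle=2F(x,s_a)-s_a\partial_sF(x,s_a)=2\Psi(x)$. Combining this with (9), (7) and Proposition 6, we get
$$\mathcal LW(x)=\Delta U(z)-\Delta V(y)-\langle x,\nabla W(x)\rangle-N\langle z-\pi_C(z),\nabla U(z)\rangle\le-2\Psi(x).\tag{11}$$

Kantorovich duality for the continuous nonnegative cost $2\Psi$ ([15], Theorem 5.10) states that the minimum of $\int2\Psi\,d\pi$ over all couplings $\pi$ of $\nu_N$ and $\gamma_k$ is attained and equals
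$$\sup\Big\{\int f\,d\nu_N-\int g\,d\gamma_k;\ f(z)-g(y)\le2\Psi(z,y)\text{ for all }z,y\Big\}.$$
Here $f$ and $g$ are bounded and continuous. Approximating $f$ from below and $g$ from above, we may take them bounded and Lipschitz.

Fix such a pair. There are Lipschitz functions $u_1,u_2$ of class $C^2$ with
$$\mathcal L_1u_1=\int f\,d\nu_N-f,\qquad\mathcal L_2u_2=\int g\,d\gamma_k-g.$$
We recall the standard reason. The map $\nabla\Phi$ is Lipschitz and $\Phi-\frac12\|\cdot\|^2$ is convex. So the diffusion semigroup $S_t$ generated by $\mathcal L_1$ preserves $\nu_N$ and contracts Lipschitz constants by the factor $e^{-t}$. Then $u_1=\int_0^\infty(S_tf-\int f\,d\nu_N)\,dt$ is a Lipschitz weak solution, and it is $C^2$ by interior elliptic regularity [8]. The same applies to $u_2$.

For $\varepsilon>0$ and $\|b\|\le1$, set
$$W(x)=u_1(z)-u_2(y)-\varepsilon\|x\|^2+\langle b,x\rangle.$$
Since $\Psi\ge0=\Psi(0)$, the function $W-\Psi$ attains its maximum in a ball that does not depend on $b$. By Lemma 5, for almost every $b$ the maximum occurs at a regular point $x$, where (11) applies. Also $\mathcal L\|x\|^2\le4k$, because $\langle z,\nabla\Phi(z)\rangle\ge0$. Therefore
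$$\int f\,d\nu_N-\int g\,d\gamma_k\le f(z)-g(y)-2\Psi(x)+4k\varepsilon+c\|b\|\le4k\varepsilon+c\|b\|,$$
with $c$ independent of $b$. Let $b\to0$ and then $\varepsilon\to0$. The supremum above is thus zero, and some coupling $\pi_N$ of $\nu_N$ and $\gamma_k$ is supported on the closed set $\{\Psi=0\}$.

As $N\to\infty$, $\nu_N$ converges to $\nu$ in total variation. The couplings $\pi_N$ are therefore tight, and a weak limit point is a coupling of $\nu$ and $\gamma_k$ supported on $\{\Psi=0\}$. Since $\hat z=z$ on $C$, this is the assertion. □

**3. Sections and projections of $B_p^n$, $p\ge1$.** We now return to the subspace $E$.

3.1. *Decomposition along flags.* Let $K\subset E$ be an admissible polytope. A *flag* is a chain $K_1\supset\cdots\supset K_k$ of faces of $K$, with $K_j$ of codimension $j$. Given a flag, let $o_j$ be the point of the affine hull of $K_j$ nearest to the origin, and let $o_0=0$. We have $\langle o_i,o_j\rangle=\|o_i\|_2^2$ for $i\le j$, so the vectors $o_j-o_{j-1}$ are pairwise orthogonal. Put $m_j=\|o_j-o_{j-1}\|_2^2$. Then
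$$m_1+\cdots+m_j=\|o_j\|_2^2\ge j.$$
With the convention $z_{k+1}=0$, define
$$Tz=\sum_{j=1}^kz_j(o_j-o_{j-1})=\sum_{j=1}^k(z_j-z_{j+1})o_j.$$
Call the flag *nondegenerate* if all $m_j>0$. In that case $T$ is an isometry from $H$ onto $E$. Otherwise its range is a proper subspace of $E$.

To each flag we associate the set
$$C=\{z\in M_+;\ T(z\wedge z_j)\in z_jK\text{ for }j=1,\ldots,k\}.$$
On $M_+$ the expression
$$T(z\wedge z_j)=\sum_{i\ge j}(z_i-z_{i+1})o_i\tag{12}$$
is linear in $z$, so $C$ is a closed convex cone. The map $s\mapsto T(z\wedge s)$ vanishes at $0$, is affine on each $[z_{j+1},z_j]$, and is constant on $[z_1,\infty)$. Consequently,
$$T(z\wedge s)\in sK\qquad\text{for all }z\in C\text{ and }s\ge0.\tag{13}$$
In particular, $C$ is stable under $z\mapsto z\wedge s$.

The points $o_j$ appear in the arguments of [10, 13, 16], where $K$ is triangulated using the nearest points of the faces themselves and each simplex is then deformed. We need pieces that embed isometrically, so we use the cones $T(C)$ instead. The recursion in the next proof is of the same kind as least angle regression [6].

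LEMMA 8. *The cones $T(C)$ of the nondegenerate flags cover $E$ up to a null set, and their interiors are pairwise disjoint.*

PROOF. Let $x\ne0$. Write $x=z_1x_1$ with $z_1>0$ and $x_1$ in a facet $K_1$. Suppose that $z_j$ and $x_j\in K_j$ have been chosen, with $j<k$. Let $x_{j+1}$ be the last point of $K_j$ on the ray from $o_j$ through $x_j$. If $x_j=o_j$, take any point of the relative boundary of $K_j$. Then $x_{j+1}$ lies in a facet $K_{j+1}$ of $K_j$, and $x_j=(1-\lambda)o_j+\lambda x_{j+1}$ for some $\lambda\in[0,1]$. With $z_{j+1}=\lambda z_j$,
$$z_jx_j=(z_j-z_{j+1})o_j+z_{j+1}x_{j+1}.$$
Since $x_k=o_k$, (12) gives $T(z\wedge z_j)=z_jx_j$ for all $j$. Thus $z\in C$ and $Tz=x$. Degenerate flags account only for a null set of points $x$.

Now let $x=Tz$, where the flag is nondegenerate and $z$ is interior to $C$. We show that $x$ determines the flag. Put $x_j=T(z\wedge z_j)/z_j$. By (12), this point has the positive barycentric coordinates $(z_i-z_{i+1})/z_j$ in the affine basis $o_j,\ldots,o_k$ of the affine hull of $K_j$. It belongs to $K$, hence to $K_j$. The map $z\mapsto x_j$ into this affine hull is open, so $x_j$ lies in the relative interior of $K_j$.

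Thus $x_j$ determines $K_j$ and $o_j$. For $j<k$, it lies strictly between $o_j$ and $x_{j+1}$. So $x_{j+1}$ is the unique point at which the ray from $x_j$, directed away from $o_j$, meets the relative boundary of $K_j$. Finally, $x_1$ is the positive multiple of $x$ on $\partial K$. The claim follows by induction. □

PROOF OF THEOREM 2. Choose a nondegenerate flag at random, each with probability $\gamma_E(T(C))$. Given the flag, let $(Z,Y)$ be the coupling of Theorem 3, and set $X=TZ$. By Lemma 8, $X$ has law $\gamma_E$, and clearly $Y$ has law $\gamma_k$. By (13), for all $s\ge0$,
$$\operatorname{dist}(X,sK)^2\le\|TZ-T(Z\wedge s)\|_2^2=\sum_im_i(Z_i-s)_+^2\le\sum_l(|Y_l|-s)_+^2=\operatorname{dist}(Y,sB_\infty^k)^2.$$
At $s=0$ this reads $\|X\|_2\le\|Y\|_2$. These two variables have the same law, so they are almost surely equal. □

3.2. *From the cube to $B_p^n$.* The remaining step is the usual real interpolation argument for the pair $(\ell_2,\ell_\infty)$ and its dual.

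PROOF OF THEOREM 1. Let $K=E\cap B_\infty^n$. On the affine hull of a face of codimension $j$, at least $j$ coordinates are identically $1$ or $-1$. So $K$ is admissible, as observed in [10]. Let $(X,Y)$ be given by Theorem 2. Since $K\subset B_\infty^n$,
$$\sum_{i=1}^n(|X_i|-s)_+^2\le\sum_{l=1}^k(|Y_l|-s)_+^2,\qquad s\ge0.\tag{14}$$
Taking $s=\|Y\|_\infty$ settles the case $p=\infty$. For $2<p<\infty$, scaling shows that $\int_0^\infty(|t|-s)_+^2s^{p-3}\,ds=c_p|t|^p$ with $0<c_p<\infty$. Integrating (14) against $s^{p-3}\,ds$ gives $\|X\|_p\le\|Y\|_p$.

Next put $\chi_s(t)=t^2-(|t|-s)_+^2$, and let $w\in\mathbb R^n$ be any vector with $P_Ew=X$. Using $K\subset B_\infty^n$, Pythagoras' theorem and Theorem 2, we get
$$\sum_{i=1}^n\chi_s(w_i)\ge\|w\|_2^2-\operatorname{dist}(w,sK)^2=\|X\|_2^2-\operatorname{dist}(X,sK)^2\ge\sum_{l=1}^k\chi_s(Y_l).\tag{15}$$
Since $0\le\chi_s(t)\le\min(2s|t|,t^2)$, for $1<p<2$ we have $\int_0^\infty\chi_s(t)s^{p-3}\,ds=c_p|t|^p$ with $0<c_p<\infty$. Hence $\|w\|_p\ge\|Y\|_p$. This extends to $p=1$ and $p=2$ by continuity. Minimizing over $w$ completes the proof. □

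REMARK. Inequalities (14) and (15) can be integrated against any positive measure in $s$. Thus the same coupling applies to every $C^1$ Orlicz function $\varphi$ with $\varphi(0)=\varphi'(0)=0$ whose derivative is convex or concave. It gives $\sum\varphi(|X_i|)\le\sum\varphi(|Y_l|)$ in the first case and the reverse inequality in the second.

3.3. *An application: spherical averages, Gaussian measure and volume.*

PROOF OF COROLLARY 1. The vectors $X/\|X\|_2$ and $Y/\|Y\|_2$ have laws $\sigma_E$ and $\sigma_k$, and the two denominators are equal. The inequalities therefore follow from Theorem 1.

Suppose that $p\ne2$, that $h$ is strictly increasing, and that one of the integrals on $E$ equals the integral on $\mathbb R^k$. Then the corresponding norm of $X$ equals $\|Y\|_p$ almost surely. Let $\tau_i=\|P_Ee_i\|_2^2\in[0,1]$ be the variance of $X_i$, so that $\sum\tau_i=k$. We must show that $k$ of the $\tau_i$ are equal to 1.

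If $\|X\|_p=\|Y\|_p$ with $p<\infty$, taking $p$th moments gives $\sum\tau_i^{p/2}=\sum\tau_i$. So each $\tau_i$ is 0 or 1.

If $\|X\|_\infty=\|Y\|_\infty$, then
$$P(\|Y\|_\infty>t)\le\sum_iP(\sqrt{\tau_i}\,|Y_1|>t).$$
Dividing by $P(|Y_1|>t)$ and letting $t\to\infty$ gives $k\le\#\{i;\ \tau_i=1\}$.

If $\|X\|_{P_EB_p^n}=\|Y\|_p$ with $1<p<2$, then for a minimizing $w$ equality holds throughout (15), for every $s>0$ by continuity. So $\operatorname{dist}(X,sK)=\operatorname{dist}(Y,sB_\infty^k)$ for all $s$. This implies $\|X\|_\infty=\|Y\|_\infty$, which is the previous case.

Finally, if $\|X\|_{P_EB_1^n}=\|Y\|_1$, then $P_EB_1^n$ and $B_1^k$ have the same volume, by polar integration. By [9], Theorem 1.1, this happens only for coordinate subspaces. □

PROOF OF COROLLARY 2. For a symmetric convex body $L\subset E$ with gauge $\|\cdot\|_L$,
$$\gamma_E(rL)=\int\gamma_k\Big(\frac r{\|\theta\|_L}B_2^k\Big)\,d\sigma_E(\theta),\qquad\mathrm{vol}_k(L)=\mathrm{vol}_k(B_2^k)\int\|\theta\|_L^{-k}\,d\sigma_E(\theta).$$
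Both integrands are strictly decreasing functions of $\|\theta\|_L$, so Corollary 1 applies. □

REMARK. The same proof gives the inequalities of Corollary 2 for every rotation invariant measure, when $E$ is identified isometrically with $\mathbb R^k$. Also, for $q\ge2$ and $1/p+1/q=1$, the support function of $E\cap B_q^n$ is $\|\cdot\|_{P_EB_p^n}$. Hence the width of $E\cap B_q^n$ in a uniformly random direction stochastically dominates that of $B_q^k$.
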